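\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\title{Convergence of the product rule in Achlioptas processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\begin{document}
\maketitle

\begin{abstract}
In this paper we study the largest component in the Achlioptas process run by the product rule. Starting from $n$ isolated vertices, every round offers $K$ random edges, and we add one that minimizes the product of the sizes of the two components it touches. Riordan and Warnke showed that the component sizes obey a law of large numbers until the susceptibility diverges. Whether such a law holds after that time has been open for every $K\ge2$.

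We prove that it holds for every sufficiently large fixed $K$: after $tn$ rounds the largest component has $(\rho(t)+o(1))n$ vertices with high probability, where $\rho$ is deterministic and continuous. For any $K\ge2$, we derive the same conclusion from one inequality on the component size distribution at the critical time. We verify this inequality for large $K$. For $K=2$ it agrees with simulations, but remains unproved.
\end{abstract}

\section{Introduction}

The \emph{random graph process} adds uniformly random edges, one at a time, to a set of $n$ isolated vertices. One of the first results about it, due to Erd\H{o}s and R\'enyi \cite{ER}, is a law of large numbers for its largest component. After $tn$ steps this component has $(\rho(t)+o(1))n$ vertices, for a deterministic function $\rho$ that vanishes up to $t=1/2$ and is positive afterwards.

Achlioptas proposed a version of this process with choice, in which every round offers $K$ random edges and one of them is added. Bohman and Frieze \cite{BF} used the choice to delay the giant component. Krivelevich, Lubetzky and Sudakov \cite{KLS} determined how fast a Hamilton cycle can be built when $K$ is much smaller or much larger than $\log n$, and Anastos \cite{A} settled the remaining range. In such problems one may design a rule that is convenient to analyze. When the rule is prescribed, even the law of large numbers can be hard to obtain.

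The best known example is the \emph{product rule}, suggested by Bollob\'as, which selects an edge minimizing the product of the sizes of the components of its endpoints. Achlioptas, D'Souza and Spencer \cite{ADS} conjectured that its phase transition is discontinuous. Riordan and Warnke \cite{RW1} disproved this. They also singled out convergence as a key question about Achlioptas processes, and left it open for the product rule. Convergence is known for bounded-size rules \cite{SW,RW1}, and for rules such as that of da Costa et al.\ \cite{dC}, where the numbers of small components satisfy closed finite systems of differential equations. For the product rule it is known up to the time at which the susceptibility diverges \cite{RW2}. It would follow at all times if a certain infinite system of equations had a unique solution \cite{RW3}. This uniqueness is a real issue: the simulations in \cite{RW4} indicate that for some natural rules the size of the giant component stays random in the limit.

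In this work we prove convergence of the product rule through its phase transition, for all large $K$. Formally, each round draws $2K$ independent uniform vertices, pairs them into $K$ edges, and adds the first edge whose product is minimal. Let $N_k(i)$ be the number of vertices in components of size $k$ after $i$ rounds, and let $L_1(i)$ be the size of the largest component.

\begin{theorem}\label{thm:main}
There is a constant $K_0$ such that the following holds for every fixed $K\ge K_0$. There are continuous functions $p_1,p_2,\ldots$ and $\rho=1-\sum_kp_k$ on $[0,\infty)$ such that, for all $k$ and $t$,
\[
N_k(tn)/n\to p_k(t)\quad\text{and}\quad L_1(tn)/n\to\rho(t)\qquad\text{in probability.}
\]
\end{theorem}

The proof has two parts, and the longer one applies to every $K\ge2$. Let $t_c$ be the time at which the susceptibility diverges. By \cite{RW2}, the fraction of vertices in components of size at least $k$ at time $t_c$ has a deterministic limit $P(k)$. Consider the following condition, which says that $P$ has no steep drops:
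\begin{equation}\tag{R}\label{R}
P(k)\le C\,(k'/k)^{\alpha}P(k')\quad\text{for all }1\le k\le k',\text{ for some $C$ and some }\alpha<\tfrac1{4K}.
\end{equation}

\begin{theorem}\label{thm:crit}
Let $K\ge2$. If \eqref{R} holds, then so does the conclusion of Theorem \ref{thm:main}.
\end{theorem}

The second part concerns only the subcritical regime, and verifies this condition.

\begin{theorem}\label{thm:reg}
Condition \eqref{R} holds for all sufficiently large $K$.
\end{theorem}

Note that we do not settle the original case $K=2$. There Theorem \ref{thm:crit} reduces the problem to an estimate on the deterministic subcritical limit. The simulations of Lee, Kim and Park \cite{LKP} suggest that $P(k)$ decays like $k^{-0.06}$, while \eqref{R} allows any exponent below $1/8$.

The proof of Theorem \ref{thm:crit} rests on the following observation. Once a giant component exists, an edge touching it loses to every edge between two finite components. Just after $t_c$, this is nearly the only way in which an edge between two large finite components gets chosen. These components therefore merge at a rate almost proportional to the product of their sizes. After a change of time we obtain a small perturbation of Smoluchowski's equation with multiplicative kernel, which can be solved by characteristics (see \cite{NZ,Rath}). We show that the perturbation is too weak to sustain a difference between two solutions.

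Section \ref{sec:eq} sets up the limit equations, and Section \ref{sec:sub} proves Theorem \ref{thm:reg}. Sections \ref{sec:super} and \ref{sec:uniq} prove Theorem \ref{thm:crit}. We close with open problems in Section \ref{sec:end}.

We write $m=2K-1$, $\theta=1/(4K)$ and $\sigma=1-1/(2K)$. The letters $C,c$ denote positive constants that may change from line to line, and $\asymp$ means equality up to such constants. Except in Section \ref{sec:pack}, they may depend on $K$ and on the constants in \eqref{R}. An event holds \textbf{whp} if its probability tends to $1$ as $n\to\infty$.

\section{The limit equations}\label{sec:eq}

In this section we reduce Theorem \ref{thm:crit} to a uniqueness statement, following the approach of \cite{RW3}. We use four results of Riordan and Warnke. Part (a) is Theorem 1 of \cite{RW2} with the remarks following it. Parts (b), (c) and (d) are Theorem 2, Lemma 4 and Theorem 3 of \cite{RW1}.

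\begin{theorem}\label{thm:RW}
The product rule has the following properties.
\begin{enumerate}[(a)]
\item There are $t_c\in(0,1]$ and continuous functions $p_k$ on $[0,t_c]$ with $N_k(tn)/n\to p_k(t)$ in probability. For $t<t_c$ we have $\sum_kp_k(t)=1$, and $p_k$ decays exponentially in $k$, uniformly on $[0,t]$. Moreover, $\sum_kkp_k(t)\to\infty$ as $t\uparrow t_c$.
\item For each $\eta>0$ there is $R$ such that, whp, $\sum_{k\ge R}N_k(i)<L_1(i)+\eta n$ for all $i$.
\item Fix $k$ and $y>0$. Whp, for all $i\le n^2$, if $\sum_{a\ge k}N_a(i)\ge yn$ then $L_1(i+\lceil 4n/(ky^m)\rceil)>yn/(2K)^2$.
\item If $N_k(tn)/n\to p_k(t)$ in probability for all $k$ and $t$, then $L_1(tn)/n\to1-\sum_kp_k(t)$ in probability, and this limit is continuous.
\end{enumerate}
\end{theorem}

A \emph{state} is a probability law with mass $p_k$ at each $k\in\mathbb N$ and mass $\rho$ at $\infty$. Let $X,X'$ be independent samples from it. We write $p(I)=\P(X\in I)$, and for real $k,x>0$ we put
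\[
F(k)=\P(X\ge k),\quad f(k)=F(k)-\rho,\quad G(x)=\P(XX'\ge x),\quad \chi=\sum_kkp_k.
\]
With $\Pi(y,z)=2\sum_{i=0}^{K-1}y^iz^{K-1-i}$, define the nonincreasing functions
\[
g(x)=\Pi\big(G(x),G(x+1)\big),\qquad h(a)=\rho\,\Pi\big(\rho^2+2\rho f(a),\,\rho^2+2\rho f(a+1)\big).
\]
Note that $2G^{K-1}\le g\le2KG^{K-1}$. A component of size $a$ merges with one of size $b$ at rate $c_b(a)=ap_bg(ab)$, and joins the giant at rate $ah(a)$. This leads to the equations
\begin{equation}\label{eq:ode}
\frac{d}{dt}F(k)=\sum_{a<k}p_a\Big(\sum_{b\ge k-a}c_b(a)+ah(a)\Big),\qquad k\in\mathbb N.
\end{equation}

Each $N_k$ changes by at most $2k$ in a round, so the processes $(N_k(tn)/n)_{k,t}$ are tight. Every subsequential limit satisfies \eqref{eq:ode} almost surely. Indeed, by (b), outside an event of probability $O(\eta)$ each offered vertex lies either in a component of size less than $R$, or in the largest one and that one has more than $R^2$ vertices. Up to $O(k\eta)$, the drift of $\sum_{a\ge k}N_a$ is therefore the right side of \eqref{eq:ode} for the empirical law with all sizes at least $R$ replaced by $\infty$. This is a polynomial in finitely many $N_a/n$, and the martingale part is $o(n)$. Now let $n\to\infty$, $R\to\infty$ and $\eta\to0$. By (c), the limit also satisfies
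\begin{equation}\label{eq:spr}
F(k,t)\ge y>0\quad\Longrightarrow\quad\rho\big(t+4/(ky^m)\big)\ge y/(2K)^2 .
\end{equation}

By a \emph{solution} we mean a path of states that satisfies \eqref{eq:ode} and \eqref{eq:spr}, and is given by (a) up to time $t_c$. In view of (d), it suffices to prove that there is only one solution. Observe that $F(k,t)$ is nondecreasing in $t$, that $P=F(\cdot,t_c)$, and that \eqref{eq:spr} gives
\begin{equation}\label{eq:env}
F(k,t)\le\big(4/(k(t_c-t))\big)^{1/m}\qquad(t<t_c).
\end{equation}
Away from the critical point uniqueness is easy.

\begin{lemma}\label{lem:late}
If $\rho(t_1)>0$, then on $[t_1,\infty)$ the function $\chi$ is integrable and $\rho$ is absolutely continuous, with $d\rho/dt=\sum_aap_ah(a)$. Two such solutions that agree at $t_1$ agree at all later times.
\end{lemma}
\begin{proof}
Since $h\ge2K\rho^m$, integrating \eqref{eq:ode} shows that $\chi$ is integrable. Letting $k\to\infty$ gives the formula for $\rho$, by dominated convergence. For two solutions put $V=\sum_k|\tilde p_k-p_k|$. With the rates of one solution held fixed, \eqref{eq:ode} is the forward equation of a Markov chain, and does not increase $V$. The two sets of jump rates from $a$ differ by at most $CaV$ in total. Hence $V'\le C\tilde\chi V$, and Gronwall's inequality applies.
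\end{proof}

\section{Subcritical regime: $t<t_c$}\label{sec:sub}

In this section we prove Theorem \ref{thm:reg}, and then derive two consequences of \eqref{R} that hold for every $K$.

\subsection{Following the large components}\label{sec:pack}

When $K$ is large, the large components advance as a narrow pack and leave little mass behind. We follow this pack through the dyadic scales, in the spirit of the layered induction of \cite{ABKU}. Here $K$ is large and $C,c$ are absolute. Put $\xi=K^{-5}$, $B=K^{1/6}$, $s_i=2^i$ and $\chi_i=\sum_{a<s_i}ap_a$.

\begin{lemma}\label{lem:pack}
There are times $0=t_0\le t_1\le\cdots<t_c$ such that, with $u_i=F(s_i,t_i)$, for all $i\le j$ we have $u_{i+1}\ge(1-2\xi)u_i$ and
\[
\chi_i(t_j)\le\xi s_iu_i\Big(1+\frac1K\sum_{0\le r<j-i}2^{-r/2}\Big),\qquad\chi(t_j)\le Bs_ju_j .
\]
\end{lemma}
\begin{proof}
The bounds are trivial at $t_0$. Given $t_j$, write $s=s_j$, $u=u_j$, $T=1/(su^m)$ and $Y=\chi_{j+1}/(su)$. Let $t_{j+1}$ be the first time $t\ge t_j$ with $Y\le1.9\xi$. We follow the process from $t_j$ for as long as $Y>1.9\xi$ and
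\begin{equation}\label{eq:boot}
\chi\le2Bsu,\qquad F(s)\le(1+1/K)u,\qquad\chi_i\le\tfrac32\xi s_iu_i\quad(i\le j),
\end{equation}
and show that \eqref{eq:boot} never becomes tight.

\emph{Bounding the rates.} Let $w(a)=\max(1,s/a)^{1/10}$. For $i\le j$ we have $p([s_{i-1},s_i))\le3\xi u_i$ and $u_i\le(1-2\xi)^{i-j}u$, so
\begin{equation}\label{eq:wake}
\sum_{a<s_i}ap_aw(a)\le C\xi s_iu_i2^{(j-i)/10}.
\end{equation}
Put $\eta=1/(10K)$. Sizes below $s$ contribute at most $CK\xi us^\eta$ to $\E X^\eta$. Applying Jensen's inequality to the other sizes gives $\E X^\eta\le(1+C/K)u(2Bs)^\eta$. By Markov's inequality for $(XX')^\eta$,
\begin{equation}\label{eq:gpack}
G(x)^K\le CB^{1/5}u^{2K}(s^2/x)^{1/10},\qquad g(ab)\le CKBu^{2K-2}w(a)w(b).
\end{equation}

\emph{Clearing the interval $[s,2s)$.} Let $\mu$ be the law of $X$ given $X\ge s$, and $y=\mu([s,2s))$. By \eqref{eq:boot}, $y\asymp Y$. Choose $z$ with $\mu([s,z))\le K^{-1/2}\le\mu([s,z])$. With probability at least $u^{2K}$ all offered vertices have component size at least $s$; condition on this. Call an edge \emph{good} if one of its sizes is less than $2s$ and the other is at most $z$. Call it \emph{bad} if both sizes lie in $[2s,z)$. An edge is good with probability at least $yK^{-1/2}$, and bad with probability at most $1/K$. Thus, with probability at least $c\min(1,y\sqrt K)$, some edge is good and none is bad. The chosen edge then has product less than $2sz$, so one of its sizes is less than $2s$. Such a merge decreases $n\chi_{j+1}$ by at least $s^2$.

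A merge can increase $\chi_{j+1}$ only if one size is below $s$ and the other is below $2s$. By \eqref{eq:wake} and \eqref{eq:gpack}, these merges contribute at most $K^2\xi Y/T$ to $Y'$. Hence
\[
Y'\le-c\min(1,Y\sqrt K)/T .
\]
So the phase lasts at most $CT$, and $y\le K^{-1/3}$ for a total time of at most $CK^{-1/3}T$.

\emph{Closing the induction.} We have $\chi'=2\int_0^\infty G(x)^K\,dx$. For $x\le4s^2$ use \eqref{eq:gpack}, and for $x\ge8B^2s^2$ use $G(x)\le\chi^2/x$. In between,
\[
G(x)\le F(s)^2(1-y^2)+2\chi_j\chi/s^2\le u^2(1+C/K-y^2).
\]
Therefore $\chi'\le C(su/T)\big(B^{1/5}+B^2\mathbf 1_{\{y\le K^{-1/3}\}}\big)$, and $\chi$ increases by at most $CB^{1/5}su\le Bsu/2$ during the phase.

Next, $F(s)\le\E\min(X/s,1)$. The right side starts below $(1+\xi)u$, and by \eqref{eq:wake} and \eqref{eq:gpack} it increases by at most $K^2\xi u$. Finally, $\chi_i'\le\sum_{a,b<s_i}ab\,p_ap_bg(ab)$, so $\chi_i$ increases by at most $K^2\xi\cdot\xi s_iu_i2^{-(j-i)/2}$.

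Thus \eqref{eq:boot} is never tight, and $t_{j+1}<t_c$ since $\chi$ stays bounded. At time $t_{j+1}$ we have $u_{j+1}\ge u-\chi_{j+1}/s\ge(1-2\xi)u$, and the remaining bounds follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Since $\chi(t_j)\ge s_ju_j\to\infty$, we have $t_j\to t_c$. Hence
\[
P(s_{i-1})-P(s_i)\le\chi_i(t_c)/s_{i-1}\le3\xi u_i\le3\xi P(s_i)
\]
for every $i\ge1$. This gives \eqref{R} with $\alpha=5K^{-5}$.
\end{proof}

\subsection{The mass left behind}

From now on $K\ge2$ is arbitrary and \eqref{R} is assumed. Put $T_k=1/(kP(k)^m)$. By \eqref{R}, $T_k\to0$, and $T_d\ge cT_k$ for $d\le k$. Part (a) below is a quantitative form of the survival argument of \cite{RW1}.

\begin{lemma}\label{lem:left}
\textup{(a)} There is $\beta\in(0,1/2]$ with $P(k')\le C(k/k')^\beta P(k)$ for $1\le k\le k'$.

\textup{(b)} If $t_c-cT_k\le t\le t_c$, then $F(d,t)\asymp P(d)$ for all $d\le k$.
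\end{lemma}
\begin{proof}
Fix $z\ge1$, put $u=P(z)$ and $T=T_z$, and consider times with $0<t_c-t\le4^{2K}T$. We have \eqref{eq:env}, as well as $F(k,t)\le Cu\max(1,z/k)^\alpha$. Since $\alpha<\theta<1/m$, these give $\E X^\theta\le Cu(zT/(t_c-t))^\theta$. Bounding $G$ by Markov's inequality, we obtain
\begin{equation}\label{eq:jump}
\sum_bc_b(a)\min(1,b/z)\le C\lambda(t)\,\frac az\max(1,z/a)^{1/4},\qquad\lambda(t)=\big(T(t_c-t)\big)^{-1/2}.
\end{equation}
The integral of $\lambda$ over these times is bounded.

By \eqref{eq:jump}, $\E\min(X/z,1)$ has derivative at most $C\lambda u$, so it is at least $u/2$ when $t_c-t\le cT$. Sizes below $z/M$ contribute at most $CM^{\alpha-1}u$ to it. Hence $F(z/M,t)\ge u/4$ for a large constant $M$, which implies (b).

For (a), let $z$ be large and $t_0=t_c-4^{2K}T$. Let $X_t$ be the Markov chain that starts at $1$ and jumps from $a$ to $a+b$ at rate $c_b(a)$. Its law is the state at time $t$, as both solve the same triangular linear system. By \eqref{eq:env}, $F(z,t_0)\le u/4$. So with probability at least $3u/4$ the chain first reaches $[z,\infty)$ during $(t_0,t_c)$. By \eqref{eq:jump}, it does so by a jump from below $z/M$ with probability at most $CM^{-1/4}u$. Thus, for a large constant $M$, it visits $[z/M,z)$ after time $t_0$ with probability at least $u/2$.

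Restart the chain at the first such visit, and suppress all jumps larger than $z$. By \eqref{eq:jump} and Gronwall's inequality its mean stays below $Cz$, so with probability at least $1/2$ it stays below $M'z$, for a constant $M'$. On this event the suppressed jumps have bounded total intensity. Hence $\P(z/M\le X_{t_c}<M'z)\ge cu\ge cP(z/M)$. That is, $P(M'z)\le(1-c)P(z/M)$, and (a) follows.
\end{proof}

\section{Barely supercritical regime: $t\downarrow t_c$}\label{sec:super}

In this section we fix a solution and estimate it just after $t_c$. We find in turn the size of the giant component, the tail of the finite components, and a local bound on their distribution.

Since $T_k\to0$, \eqref{eq:spr} shows that $\rho(t)>0$ for all $t>t_c$. Since $P(k)\to0$, we have $\rho(t)\to0$ as $t\downarrow t_c$. With Lemma \ref{lem:late}, it follows that the state is continuous in total variation, so each $F(k,\cdot)$ is continuously differentiable.

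\subsection{Changing the clock}

Let $g_\infty=2K(2\rho-\rho^2)^{K-1}$, the limit of $g(x)$ as $x\to\infty$, and use the clock $\tau=\int_{t_c}^tg_\infty\,dt$. All statements below concern small $\tau>0$. Write
\[
g/g_\infty=1+\gamma,\qquad h/g_\infty=\kappa+\psi,\qquad\kappa=\rho^K(2-\rho)^{1-K},\qquad\zeta=\rho-\kappa .
\]
The functions $\gamma$ and $\psi$ are nonnegative and nonincreasing. Also, $\psi(a)/\rho$ is a smooth function of $(\rho,f(a),f(a+1))$ that vanishes when $f(a)=f(a+1)=0$. In particular $\psi(a)\le C\rho f(a)$.

Let $\Phi(x)=1-\sum_ap_ae^{-xa}$, and let $Q(\phi)$, $\rho\le\phi<1$, be its inverse function. We call $\phi$ a \emph{level}. Equation \eqref{eq:ode} gives, for $x>0$ and $\phi>\rho$,
\begin{equation}\label{eq:pde}
\partial_\tau\Phi=(\Phi-\zeta)\Phi_x+\cE,\qquad\partial_\tau Q=-(\phi-\zeta)-\cE(Q)Q_\phi,
\end{equation}
where
\begin{equation}\label{eq:E}
\cE(x)=\sum_aap_ae^{-xa}\Big(\sum_bp_b(1-e^{-xb})\gamma(ab)+\psi(a)\Big)\ge0 .
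\end{equation}
We measure the finite tail by $U(d)=\Phi(1/d)-\rho$. This function is decreasing, $dU(d)$ is increasing, and $f(d)\le2U(d)$. Let $s=s(\tau)$ be the least integer with $sP(s)\ge1/\tau$, so that $sP(s)\tau\asymp1$.

\begin{lemma}\label{lem:rough}
We have $\rho\asymp P(s)$, $t-t_c\asymp1/(s\rho^K)$ and $F(k)\asymp P(\min(k,s))$. Moreover, $U(d)\asymp P(d)$ for $1\le d\le s$.
\end{lemma}
\begin{proof}
Take $k=Ms$ and $\phi=\Phi(1/k,0)\asymp P(k)$. If $\rho(\tau)\le\phi/2$, then \eqref{eq:pde} gives $0\le Q(\phi,\tau)\le1/k-\tau\phi/2$, which is false for a large constant $M$. Thus $\rho\ge cP(s)$. Using this at all earlier times, together with \eqref{R}, we get $t-t_c=\int d\tau/g_\infty\le C/(sP(s)^K)$.

For the upper bound, fix $k$, write $\bar a=\min(a/k,1)$, and let $W=\E\bar X^\theta$. Then $W(t_c)\le CP(k)$. Also $G(x)\le3W\max(1,k^2/x)^\theta$, so $g(ab)\le CW^{K-1}(\bar a\bar b)^{-(K-1)\theta}$. The giant can be treated as the case $b=\infty$, since $h(a)\le\rho g(ak)$. For $a<k$ we have $a(\overline{a+b}^{\,\theta}-\bar a^\theta)\le Ck(\bar a\bar b)^{(1+\theta)/2}$. As $(1+\theta)/2-(K-1)\theta\ge\theta$, it follows that $dW/dt\le CkW^{K+1}$. Hence $F(k)\le W\le CP(k)$ while $t-t_c\le c/(kP(k)^K)$. This covers $k\le cs$, and the first three claims follow.

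For $d\le s$, Lemma \ref{lem:left}(a) gives $F(d/M)\ge2\rho$ for a large constant $M$. So $U(d)\ge cf(d/M)\ge cP(d)$. The reverse inequality follows from \eqref{R}.
\end{proof}

Consequently $\rho(\tau')\asymp\rho(\tau)$ when $\tau'\asymp\tau$, and $\rho(\tau')\le C(\tau'/\tau)^\beta\rho(\tau)$ for $\tau'\le\tau$. The next lemma converts bounds on $U$ into bounds on the mass at a given scale.

\begin{lemma}\label{lem:taub}
Suppose that $c(D/d)^\beta\le U(d)/U(D)\le C(D/d)^{1/2}$ for $1\le d\le D\le D_0$. Then there is a constant $M_0$ such that, for $1\le d\le D_0/M_0$,
\[
p([d/M_0,M_0d])\ge U(d)/3,\qquad\Phi_x(1/d)\asymp dU(d),\qquad-\Phi_{xx}(1/d)\asymp d^2U(d).
\]
\end{lemma}
\begin{proof}
Sizes above $M_0d$ contribute at most $2U(M_0d)$ to $U(d)$. Sizes below $d/M_0$, if there are any, contribute at most $2U(d/M_0)/M_0$. Both terms are at most $U(d)/3$ for large $M_0$. This gives the lower bounds, and the upper bounds hold term by term.
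\end{proof}

\subsection{The tail of the finite components}

Put $k_*=s\rho^{2-2K}$ and $w(a)=\max(1,s/a)^{1/4}$. We will sometimes work in the \emph{units of time $\tau$}. Writing $\varrho$ for the number $\rho(\tau)$, this means that masses and levels are divided by $\varrho$, times by $\tau$, and $x$ by $\varrho\tau$, while sizes are multiplied by $\varrho\tau\asymp1/s$. Equations \eqref{eq:pde} and \eqref{eq:E} keep their form. In these units, at times comparable to $\tau$,
\begin{equation}\label{eq:units}
\kappa\asymp\varrho^{K-1},\qquad\psi\le C\varrho f,\qquad\sum_{a\le s}ap_aw(a)\le C .
\end{equation}

\begin{lemma}\label{lem:tail}
We have $U(d)\asymp\rho\sqrt{s/d}$ for $s\le d\le k_*$, and $U(d)\asymp\kappa k_*/d$ for $d\ge k_*$. Moreover, $d\rho/d\tau\asymp\rho/\tau$ and $\gamma(ab)\le C\rho^{1/4}w(a)w(b)$.
\end{lemma}
\begin{proof}
Let $\hat G(x)=\P(x\le XX'<\infty)$ and $k_1=s\varrho^{-K}$. At times comparable to $\tau$,
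\begin{equation}\label{eq:Ghat}
\hat G(x)\le2f(k_1)+x^{-\theta}\big(\E\min(X,k_1)^\theta\big)^2\le2f(k_1)+C\varrho^{3/2}(s^2/x)^\theta .
\end{equation}
Since $\gamma\le(1+\hat G/\rho)^{K-1}-1$, we obtain
\begin{equation}\label{eq:gamma}
\gamma(ab)\le C\eps\,w(a)w(b),\qquad\text{where }\eps=\varrho^{1/2}+f(k_1)/\varrho\le C .
\end{equation}
Now $f(k_1)\le\chi/k_1$, and $\int\kappa\chi\,d\tau'\le\varrho$ by Lemma \ref{lem:late}. So the average of $\eps$ over $[c\tau,\tau]$ is $O(\varrho^{1/2})$.

We prove that $U(d)\asymp\rho\sqrt{s/d}$ for $s\le d\le s/\ell^2$, successively for
\[
\ell=1,\ \rho^{2/8},\ \rho^{3/8},\ \rho^{4/8},\ \ldots,\ \rho^{K-1}.
\]
There are boundedly many steps, so the constants may deteriorate at each one. The case $\ell=1$ is Lemma \ref{lem:rough}. Once the case $\ell=\rho^{1/4}$ is known we have $\eps\le C\varrho^{1/4}$ pointwise, which gives the claim on $\gamma$. Assume the estimate for $\ell$ at all small times, and let $\ell'$ be the next value. Work in the units of time $\tau$, so that $\kappa\le C\ell'$.

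\emph{Step 1: an almost explicit formula.} Choose $\tau_2$ with $\rho(\tau_2)=\rho(\tau)-\ell/2$, and let $I=[\rho(\tau_2),\rho(\tau)+\ell]$. For a large constant $M$, choose $\tau_1$ with $\rho(\tau_1)=\rho(\tau_2)-M\ell$, or with $\rho(\tau_1)=\rho(\tau_2)/M$ if $\ell=1$. Then $\tau_1\asymp\tau$. By Lemma \ref{lem:taub}, the function $q=Q(\cdot,\tau_1)$ satisfies
\[
q\asymp\ell^2,\qquad q''=-\Phi_{xx}/\Phi_x^3\asymp1\qquad\text{on }I.
\]
At the top level of $I$, $Q$ decreases at rate at least $\ell$, so $\tau-\tau_1\le C\ell$.

Let $\tau'\in[\tau_1,\tau]$, let $\phi\in I$ exceed $\rho(\tau')$, and put $x=Q(\phi,\tau')\le C\ell^2$. Then $\Phi_x\ge c/\ell$ and $U(1/x)\le C\ell$. Splitting at size $\ell^{-2}$ and summing over dyadic blocks gives $\sum_aap_ae^{-xa}f(a)\le C\log(2/\ell)+C\ell\Phi_x$. By \eqref{eq:E}, \eqref{eq:units} and \eqref{eq:gamma}, it follows that $\cE/\Phi_x\le C\ell(\eps+\varrho\log(1/\varrho))$. Integrating \eqref{eq:pde}, we get
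\begin{equation}\label{eq:window}
Q(\phi,\tau')=q(\phi)-(\tau'-\tau_1)\phi+\int_{\tau_1}^{\tau'}\zeta+O(\ell'^2).
\end{equation}

\emph{Step 2: the slope at the giant is small.} For $\tau'\in[\tau_2,\tau]$ put $S(\tau')=q'(\rho(\tau'))-(\tau'-\tau_1)$. Since $Q(\rho(\tau'),\tau')=0$, \eqref{eq:window} gives
\begin{equation}\label{eq:parab}
Q(\rho(\tau')+y,\tau')=Sy+\Theta(y^2)+O(\ell'^2)\qquad(0\le y\le\ell).
\end{equation}
Taking $y=\ell'$ shows that $S\ge-C\ell'$. Next, the main term of \eqref{eq:window} at $\phi=\rho(\tau')$ is $O(\ell'^2)$, and its differential is $S\,d\rho-\kappa\,d\tau'$. So on every subinterval of $[\tau_2,\tau]$,
\begin{equation}\label{eq:Sint}
\int S\,d\rho=\int\kappa\,d\tau'+O(\ell'^2).
\end{equation}
Apply this to the initial interval on which $\rho$ increases by $\ell/4$. The right side is $O(\ell\ell')$, so $S\le C_1\ell'$ at some time in that interval, for a constant $C_1$ that we may take large. On any later interval where $S\ge C_1\ell'$, \eqref{eq:Sint} bounds the increase of $S^2/2$ by
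\[
\int q''S\,d\rho-\int S\,d\tau'\le\int(C\kappa-S)\,d\tau'+C\ell'^2\le C\ell'^2 .
\]
Hence $|S|\le C\ell'$ from then on. Now \eqref{eq:parab} gives $Q(\rho+y,\tau)\asymp y^2$ for $C\ell'\le y\le\ell$, which is the required estimate for $\ell'$. The bound on $S$ and $q''\asymp1$ also give $\rho(\tau)-\rho(\tau-\ell')\le C\ell'$.

\emph{Step 3: the cutoff.} At the last step $\ell'\asymp\kappa$. The truncated sums $\chi^R=\sum_a\min(a,R)p_a$, $R\ge s$, satisfy $\partial_\tau\chi^R\le C(\chi^R)^2$, by \eqref{eq:units} and \eqref{eq:gamma}. Therefore $1/\chi(\tau')\le1/\chi(\tau)+C(\tau-\tau')$, and
\[
C\kappa\ge\rho(\tau)-\rho(\tau-\ell')\ge c\kappa\int_{\tau-\ell'}^\tau\chi\ge c\kappa\log(1+\kappa\chi(\tau)).
\]
Thus $\chi\le C/\kappa$, which in the original units reads $\chi\le C\kappa k_*$. Since $c\kappa k_*\le dU(d)\le\chi$ for $d\ge k_*$, the second estimate follows. Finally, in the units of time $\tau$, $\sum_aap_af(a)\le C\log(1/\varrho)$, so $d\rho/d\tau=\kappa\chi+O(\varrho\log(1/\varrho))\asymp1$.
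\end{proof}

\subsection{Local regularity}

The product rule is sensitive to near ties, so we must exclude concentration on short intervals. We use a maximum principle for pairs of points, an idea due to Ishii and Lions \cite{IL} in the theory of elliptic equations.

\begin{lemma}\label{lem:holder}
For small $\tau$ and all $k,d\in\mathbb N$, we have $p([k,k+d))\le CU(k)(d/k)^\sigma$.
\end{lemma}

In this subsection we use the clock $t$, and we also need times before $t_c$, where $\rho=\kappa=0$ and $k_*=\infty$. Call $(k,t)$ \emph{admissible} if $t_c-c_0T_k\le t\le t_c+c_0$, for a small constant $c_0$. At such a pair, Lemmas \ref{lem:left}, \ref{lem:rough} and \ref{lem:tail} describe $F$ and $U$ at all sizes up to a large multiple of $k$. In particular, $F$ satisfies \eqref{R} there, and for $d\le D$ in this range,
\[
U(D)\le C(d/D)^\beta U(d),\qquad U(d)+\kappa\le C(D/d)^{1/2}(U(D)+\kappa).
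\]
We record some consequences. First,
\begin{equation}\label{eq:doub}
G(x')\le C(x/x')^\theta G(x),\qquad g(x')\le C(x/x')^{1/4}g(x)\qquad(x'\le x\le4k^2).
\end{equation}
Indeed, if one factor is at least $\sqrt x$, condition on it and apply \eqref{R} to the other. The remaining pairs contribute at most $x'^{-\theta}(\E\min(X,\sqrt x)^\theta)^2\le C(x/x')^\theta F(\sqrt x)^2$.

Next, put
\[
R(k,d)=\sum_bc_b(k)\min(1,b/d),\qquad\nu(k,d)=kg(kd)(U(d)+\kappa).
\]
The bounds above give
\begin{equation}\label{eq:dyad}
\sum_{D\le k\text{ dyadic}}kg(kD)U(D)\min(1,D/d)\le C\nu(k,d),
\end{equation}
and so $R(k,d)\le C\nu(k,d)$. Splitting the sum that defines $R(k,D)$ at $b=\sqrt{dD}$ now gives
\begin{equation}\label{eq:R}
R(k,D)\le C(d/D)^{\beta/2}\nu(k,d)\qquad(d\le D\le k).
\end{equation}
Finally, Lemma \ref{lem:taub} and the bound $p_1\ge c$ give $R(k,k)\ge ckg(k^2)U(k)$. They also give a constant $M_1$ such that, for $d\le k/M_1$,
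\begin{equation}\label{eq:gain}
\min\Big\{\sum_{d\le b\le M_1d}c_b(k),\ \sum_{b\le d}c_b(k)(b/d)^2\Big\}+kg_\infty\kappa\ge c\,\nu(k,d).
\end{equation}
The term $kg_\infty\kappa$ is needed only for $d\ge k_*/M_1$, where it suffices by itself.

\begin{proof}[Proof of Lemma \ref{lem:holder}]
We prove the bound with an exponent $\omega$ in place of $\sigma$, in two passes. The first gives a small $\omega=\sigma_0>0$ at all admissible pairs, after decreasing $c_0$. The second gives $\omega=\sigma$ for $t>t_c$.

Fix $(k_0,t_0)$. Let $T=(t_0-t_c)/2$ if $t_0>t_c$ and $k_0\ge s$ at time $t_0$. Otherwise let $T=c_1T_{k_0}$, with $c_1$ small. Throughout $[t_0-T,t_0]$ we have $U(k_0,t)\asymp U(k_0,t_0)$, and $R(k,k)\ge ck/(k_0T)$ for $k\le k_0$. Put $\vartheta=(t-t_0+T)/T$ and $j=1+2/\beta$. We claim that, for a large constant $L$ and all $k+d\le k_0$,
\[
p([k,k+d))<B(k,d):=L\,U(k_0,t_0)\,(d/k)^\omega\big(k_0/(\vartheta k)\big)^j .
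\]
Taking $t=t_0$ and $k_0\asymp k$ then proves the required bound.

Suppose that equality first occurs for $I=[k,k+d)$, and write $B=B(k,d)$ and $\nu=\nu(k,d)$. Since $p(I)\le2U(k)\le C(k_0/k)U(k_0,t_0)$, we have $d/k\le(C/L)(\vartheta k/k_0)^{j-1}$. By \eqref{eq:R}, both $R(k,k)$ and $|\partial_tB|/B=j/(\vartheta T)$ are $o(\nu)$ as $L\to\infty$. It thus suffices to show that $\partial_tp(I)\le-cB\nu+CBR(k,k)$.

The giant removes mass from $I$ at rate at least $Bkg_\infty\kappa$. Jumps of size $b\ge k/2$ bring in mass at rate at most $CB\sum_{a\le k}ap_ag(ak)\le CBR(k,k)$, because for each $a$ the relevant $b$ lie in an interval of mass at most $CB$. For $b<k/2$, let $c_b^+$ and $c_b^-$ be the maximum and minimum of $c_b$ on $[k-b,k+d]$. Both are comparable to $c_b(k)$. Comparing $I$ with neighbouring intervals gives the following bounds.
\begin{itemize}
\item The mass that can enter $I$ by a jump of size $b$ is at most $B(k-b,d+b)-B$, and at most $B(k-b,d)\le B(1+Cb/k)$.
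\item The mass that can leave $I$ by such a jump is $B$ if $b\ge d$, and at least $B-B(k,d-b)$ if $b\le d$.
\end{itemize}

\emph{First pass.} By \eqref{eq:gain}, the total outflow is at least $cB\nu$. Let $M$ be large, with $(1+M)^\omega\le2$. Using the first bound on entering mass for $b\le Md$ and the second for $b>Md$, the inflow is at most
\[
CB\big[((1+M)^\omega-1)R(k,d)+R(k,Md)+R(k,k)\big].
\]
By \eqref{eq:R}, the first two terms are less than half the outflow if we choose $M$ large and then $\omega=\sigma_0$ small.

\emph{Second pass.} For $0\le z\le1$ we have $(1+z)^\sigma+(1-z)^\sigma-2\le-cz^2$. Apply this with $z=b/d$ for $b\le d$, and use the second bound on entering mass for $b>d$. With \eqref{eq:gain}, this yields
\[
\partial_tp(I)\le B\Big[-c\nu+CR(k,k)+\sum_{b<k/2}(c_b^+-c_b^-)\min(1,b/d)\Big].
\]
It remains to make the last sum a small multiple of $\nu$. The terms with $b\ge\sqrt{dk}$ contribute $o(\nu)$, by \eqref{eq:R}. For the others put $y=2\sqrt{d/k}$ and $\pi_b=\P(|XX'/(kb)-1|\le y)$, so that
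\[
c_b^+-c_b^-\le Cc_b(k)\big(y+\pi_b/G(kb)\big).
\]
We claim that, for a large constant $A$ and every dyadic $D\le\sqrt{dk}$,
\[
\sum_{D\le b<2D}p_b\pi_b\le C(Ay+1/A)^{\sigma_0}U(D)G(kD).
\]
If $D\ge A$, condition on $XX'$ and apply the first pass to $b$. If $D<A$, fix $b$. When the smaller of $X,X'$ is at least $A$, condition on the larger and apply the first pass to the smaller. Otherwise the larger lies in $[k/(2A),4Ak]$, and we apply the first pass to it, which is allowed if $c_1$ is small. This proves the claim. By \eqref{eq:dyad}, we finish by choosing $A$ large, then $c_1$ small, and then $L$ large.
\end{proof}

Conditioning on the smaller factor, we deduce that for small $\tau$, $x\ge1$ and $0\le y\le1$,
\begin{equation}\label{eq:ties}
\P\big(x\le XX'\le(1+y)x\big)\le C(y+x^{-1/2})^\sigma G(x).
\end{equation}

\section{Uniqueness at the critical point}\label{sec:uniq}

In this section we prove Theorem \ref{thm:crit}. Take two solutions, mark the second with a tilde, and compare them at equal values of $\tau$. The estimates of Section \ref{sec:super} hold for both, with the same $s$. We write $\delta$ for the difference between corresponding quantities, and from now on $g,h,c_b,R,\nu$ are divided by $g_\infty$. Put
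\[
\Delta_k=\delta F(k),\qquad\cN=\sup_{0<\tau\le\tau_0}\ \sup_k\ |\Delta_k(\tau)|/\rho(\tau).
\]
Our aim is to show that $\cN\le\cN/2$ for small $\tau_0$. No constant below depends on $\tau_0$. The argument has three stages:
\begin{enumerate}[(1)]
\item Derive an equation for $\Delta_k$, and deduce that $\Delta_k-\delta\rho$ decays for $k\gg k_*$.
\item Show that the Laplace transform of $\Delta$ is much smaller than $\cN\rho$.
\item Show that $\Delta_k$ varies slowly in $\log k$, so that it is controlled by its Laplace transform.
\end{enumerate}

\subsection{The equation for the difference}

Put $r(k)=\rho\sqrt{sk}+\kappa k^{2/3}k_*^{1/3}$. The first term dominates for $k\le k_*$, and the second for $k\ge k_*$.

\begin{lemma}\label{lem:diff}
We have $\cN\le C$, and
\begin{equation}\label{eq:diff}
\partial_\tau\Delta_k=\sum_{b\le k/2}c_b(k)(\Delta_{k-b}-\Delta_k)+\kappa\sum_{a<k}(\Delta_a-\Delta_k)+O(\cN\rho\,r(k)).
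\end{equation}
\end{lemma}
\begin{proof}
We first check that
\begin{equation}\label{eq:star}
\sum_bc_b(k)\big(\min(1,b/k)+(kb)^{-1/2}\big)^\sigma\le C\,r(k)\rho/F(k).
\end{equation}
Let $k\le s$. By \eqref{eq:doub} and $P(k)\ge ck^{-1/8}$, and since $\sigma\ge3/4$, the left side is at most $Ckg(k^2)P(k)$. As $g(k^2)\le C(F(k)/\rho)^{K-1}$ and $(K+1)\theta<1/2$, this suffices. Now let $k\ge s$. For the term $\min(1,b/k)$, sum over dyadic blocks, using Lemma \ref{lem:tail} and $g(kb)\le Cw(b)$. The other term contributes at most $Ck^{1-\sigma/2}\rho^{1-K}$. This is at most $C\kappa k(s/k)^{\sigma/2}$, because $\rho\ge cs^{-\theta}$ and $m\theta=\sigma/2$. This proves \eqref{eq:star}. In particular, $R(k,k)\le Cr(k)$.

Next, treat $a\le k/2$ directly, and apply Lemma \ref{lem:holder} to dyadic ranges of $k-a$. With \eqref{eq:doub} and \eqref{eq:star}, this gives
\begin{equation}\label{eq:flux}
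\sum_{a<k}ap_ag(a(k-a))\le Cr(k),\qquad\sum_{a<k}ap_ag(a(k-a))f(k-a)\le C\rho\,r(k).
\end{equation}
Since $h\le C\rho$, it follows that $\partial_\tau F(k)\le C\rho\,r(k)\le C\rho/\tau$ for $k\le s$. Integrating, $0\le F(k)-P(k)\le C\rho$ for these $k$. For $k\ge s$ we have $F(k)\le C\rho$. The same holds for $\tilde F$, so $\cN\le C$.

Now subtract the two copies of \eqref{eq:ode}. Consider first the terms in which $\tilde p_a$ multiplies a difference of rates. We have $|\delta G|\le2\cN\rho$, so $|\delta g|\le C\cN g$. Also $|\delta h|\le C\cN\rho$. Summation by parts gives $|\sum_{b\ge k-a}\delta p_b\,\tilde g(ab)|\le C\cN\rho\,g(a(k-a))$. By \eqref{eq:flux}, all these terms are $O(\cN\rho\,r(k))$.

The remaining terms are
\[
\sum_b\ \sum_{k-b\le a<k}c_b(a)\,\delta p_a+\sum_{a<k}a(\kappa+\psi(a))\,\delta p_a .
\]
For $b\le k/2$, replace $c_b(a)$ by $c_b(k)$. This produces the first sum in \eqref{eq:diff}. The error is at most $C\cN\rho$ times the variation of $c_b$ on $[k-b,k]$, and these variations sum to $O(r(k))$ by \eqref{eq:ties} and \eqref{eq:star}. For $b>k/2$, the variation of $c_b$ on $[0,k]$ is $O(c_b(k))$, by \eqref{eq:doub}. The term with $\kappa$ is the second sum in \eqref{eq:diff}. Finally, $a\psi(a)$ has variation $O(kU(k))=O(r(k))$ on $[0,k]$.
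\end{proof}

We assume from now on that $\cN>0$.

\begin{lemma}\label{lem:decay}
For all $k$, we have $|\delta f(k)|\le C\cN\rho\,(k_*/k)^{1/3}$.
\end{lemma}
\begin{proof}
Fix $\tau$, and for $\tau'\in(\tau/2,\tau]$ put
\[
v(k)=L\cN\rho(\tau)\big(k_*(\tau)/k\big)^{1/3}\,\tau/(\tau'-\tau/2).
\]
We claim that, for a large constant $L$, $|\Delta_k-\Delta_{k'}|<2v(k)-v(k')$ whenever $k<k'$. Letting $k'\to\infty$ then gives the lemma.

Restrict to $k'$ below an arbitrary bound, and consider the first time of equality. By symmetry, say that $\Delta_k-\Delta_{k'}=B:=2v(k)-v(k')$. Since $B\le2\cN\rho$, both $k/k_*$ and $\kappa k(\tau'-\tau/2)$ tend to infinity with $L$. We evaluate $\partial_\tau(\Delta_k-\Delta_{k'})$ by \eqref{eq:diff}. The terms with $\kappa$ contribute
\[
-\kappa kB+\kappa\sum_{k<a<k'}(\Delta_{k'}-\Delta_a)\le-\kappa kB-\kappa\sum_{k<a<k'}(v(a)-v(k'))\le-c\kappa\big(kB+k'v(k')\big).
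\]
We have $\Delta_{k-b}-\Delta_k\le CBb/k$. Also $\Delta_{k'}-\Delta_{k'-b}\le0$ if $k'-b\ge k$; otherwise $k'\le2k$ and this difference is at most $CBb/k$. So the jump terms contribute at most $CBr(k)=o(\kappa kB)$. The error terms are $O(\kappa k'v(k')/L)$, and $|\partial_{\tau'}B|=o(\kappa kB)$. For large $L$ this is a contradiction.
\end{proof}

\subsection{The Laplace transform of the difference}

Note that $\delta\Phi(x)=\int_0^\infty xe^{-xy}\Delta_y\,dy$. Hence $|\delta\Phi|\le\cN\rho$ and $|\delta\Phi_x|\le2\cN\rho/x$. The next lemma improves the first bound.

\begin{lemma}\label{lem:laplace}
For all $\eta,A>0$, if $\tau_0$ is small enough, then $|\delta\Phi(x)|\le\eta\cN\rho$ for $0\le x\le A/s$ and $\tau\le\tau_0$.
\end{lemma}
\begin{proof}
Since $\delta\hat G(x)=\sum_b(p_b+\tilde p_b)\,\delta f(x/b)$, Lemma \ref{lem:decay} and \eqref{R} give
\[
|\delta\hat G(x)|\le C\cN\rho\,F(x/k_*)\le C\cN\rho^{3/2}\max(1,s^2/x)^\theta .
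\]
Together with \eqref{eq:Ghat}, this yields $|\delta\gamma(ab)|\le C\cN\rho^{1/4}w(a)w(b)$.

Work in the units of time $\tau$, put $\eps=\varrho^{1/4}$, and consider times $\tau'\in[\tau/M,\tau]$ and bounded $x$ and $\phi$. Constants may depend on $A$, and in Steps 1 and 2 also on $M$. Put $u=\kappa+\sqrt x$. By Lemmas \ref{lem:taub} and \ref{lem:tail}, $U(1/x)\asymp x/u$ and $\Phi_x\asymp1/u$. Thus at $x=Q(\phi)$ we have $Q_\phi\asymp u\asymp\phi-\rho+\kappa$.

\emph{Step 1: the perturbation is small.} We claim that
\begin{equation}\label{eq:Eb}
\cE\le C\eps,\qquad|\cE_x|\le C\eps/u^2,\qquad|\delta\cE|\le C\eps\cN/u,
\end{equation}
and that, for $x\ge\kappa^2$, also $|\cE_{xx}|\le C\eps/u^4$ and $|\delta\cE_x|\le C\eps\cN/u^3$. Indeed, the quantities
\[
\sum_aap_ae^{-xa/2}w(a),\qquad\frac1x\sum_bp_b(1-e^{-xb})w(b),\qquad\sup_a\,af(a)e^{-xa/2}
\]
are all $O(1/u)$, and $\sum_aap_af(a)\le C\log(1/\varrho)$. Inserting $\gamma(ab)\le C\eps w(a)w(b)$ and $\psi\le C\varrho f$ in \eqref{eq:E} gives the first two bounds.

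For $\delta\cE$, change one of $\gamma,\psi,p_a,p_b$ at a time. In the first two cases use the bound on $\delta\gamma$ and $|\delta\psi|\le C\varrho\cN(1+f)$. In the last two, sum by parts, using $|\delta f|\le2\cN$. The coefficient has total variation $O(\eps/u)$. To see this, use the monotonicity of $\gamma$ and $\psi$ on each dyadic block, treating $b\ge1/x$ as one block. Each further derivative in $x$ costs a factor $O(1/x)$, which proves the claim.

\emph{Step 2: $\delta Q$ is nearly constant.} Let $\bar\rho=\max(\rho,\tilde\rho)$ and $\ell=\kappa+\cN$. For $\phi>\bar\rho$, \eqref{eq:pde} gives
\begin{equation}\label{eq:transport}
\partial_\tau\delta Q+V\partial_\phi\delta Q=\delta\zeta-\Sigma,\qquad V=\tilde\cE(\tilde Q),\quad\Sigma=\big(\tilde\cE(\tilde Q)-\cE(Q)\big)Q_\phi .
\end{equation}
If $u\ge C\cN$, then $\tilde u\asymp u$ and $|\delta Q|\le C\cN u$, so \eqref{eq:Eb} gives $|\Sigma|\le C\eps\cN$. If $u\le C\cN$, the same follows from $\cE,\tilde\cE\le C\eps$. When $\phi-\bar\rho\ge C\ell$ we also have $|\Phi_{xx}|\le C/u^3$, hence $Q_{\phi\phi}\le C$ and $|\delta Q_\phi|\le C\cN$. In that range, Step 1 and the chain rule give $|V_\phi|\le C\eps/u$ and $|\Sigma_\phi|\le C\eps\cN/u$.

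Follow two characteristics $d\phi/d\tau'=V$ backwards from levels $\phi_1,\phi_2\ge\bar\rho(\tau)$. As $0\le V\le C\eps$ and $\bar\rho$ grows at rate at least $c$, at time $\tau'$ both exceed $\bar\rho(\tau')+c(\tau-\tau')$. The values of $V$ on them, and those of $\Sigma/\cN$, therefore differ by at most
\[
C\eps\,\frac{|\phi_1-\phi_2|+\ell}{\ell+\tau-\tau'} .
\]
The integral of $\eps/(\ell+\tau-\tau')$ is $O(\eps\log(1/\varrho))=o(1)$. So $|\phi_1-\phi_2|+\ell$ changes by a factor $1+o(1)$, and $\delta Q(\phi_1)-\delta Q(\phi_2)$ changes by $o(\cN(|\phi_1-\phi_2|+\ell))$.

At time $\tau/M$ these levels correspond to $x\asymp1$. There $\Phi_x\asymp1$, $|\Phi_{xx}|\le C$ and $|\delta\Phi|+|\delta\Phi_x|\le C\cN M^{-\beta}$, with constants independent of $M$. Hence $|\delta Q_\phi|\le C\cN M^{-\beta}$ at that time. Choosing $M$ large and then $\tau_0$ small, we obtain, for any given $\eta_0>0$ and all $\tau\le\tau_0$,
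\begin{equation}\label{eq:lip}
|\delta Q(\phi_1,\tau)-\delta Q(\phi_2,\tau)|\le\eta_0\cN(|\phi_1-\phi_2|+\ell).
\end{equation}

\emph{Step 3: the constant is small.} Let $y=\delta Q(\bar\rho)$. Then $y$ and $\delta\rho$ have opposite signs, $|y|\le C|\delta\rho|\,\ell$, and $\delta\zeta=(1+o(1))\delta\rho$. For $\tau'\in[\tau/2,\tau]$, follow the characteristic from $(\bar\rho(\tau),\tau)$ back to time $\tau'$, and apply \eqref{eq:lip} there. This gives
\[
\Big|y(\tau)-y(\tau')-\int_{\tau'}^\tau\delta\zeta\Big|\le C\eta_0\cN(\tau-\tau'+\ell).
\]
Let $\eta_1$ be a large multiple of $\eta_0$, and suppose that $|y(\tau)|\ge\eta_1\cN(\varrho^{K-1}+\cN)$. Going backwards, as long as $|y|$ stays above half this bound we have $|\delta\zeta|\ge c\eta_1\cN$, with sign opposite to $y$. Hence
\[
|y(\tau')|\ge|y(\tau)|+c\eta_1\cN(\tau-\tau')-C\eta_0\cN(\tau-\tau'+\ell).
\]
So $|y|$ stays above half the bound down to time $\tau/2$, and $|y(\tau/2)|\ge|y(\tau)|$. In the original units the bound is $\eta_1\cN\rho\tau(\rho^{K-1}+\cN)$, which increases with $\tau$. We may therefore repeat the argument at $\tau/2,\tau/4,\ldots$, contradicting $y\to0$ as $\tau\to0$.

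With \eqref{eq:lip}, it follows that $|\delta Q(\phi)|\le C\eta_1\cN(\ell+\phi-\bar\rho)$. Now suppose, by symmetry, that $z=\delta\Phi(x)>0$. Put $\phi=\tilde\Phi(x)$ and $u=\phi-\rho+\kappa\ge z$. Then
\[
czu\le Q(\phi)-x=|\delta Q(\phi)|\le C\eta_1\cN(u+\cN).
\]
Thus $z\le C\sqrt{\eta_1}\,\cN$, and $\eta_1$ is arbitrarily small.
\end{proof}

\subsection{From the Laplace transform back to the sizes}

\begin{lemma}\label{lem:equi}
For all $\eta>0$ and $A\ge1$ there are $M'$ and $L$ such that $|\Delta_k|\le\eta\cN\rho$ for $k\le s/M'$, and
\[
|\Delta_k-\Delta_{k+d}|<\cN\rho\big(3\eta+L(d/k)^{\beta/2}\big)\qquad(k+d\le Ak_*).
\]
\end{lemma}
\begin{proof}
Fix $\tau$, and choose a constant $M$ with $\rho(\tau/M)\le\eta\rho(\tau)/2$. We prove both bounds at all times in $[\tau/M,\tau]$, with $\rho,s,k_*$ in the statement evaluated at $\tau$. They hold at the initial time. At a maximum of $|\Delta_k|$ over $k\le s/M'$, the two sums in \eqref{eq:diff} do not increase $|\Delta_k|$. Also $\tau r(k)\le C/\sqrt{M'}$ for these $k$. This gives the first bound for large $M'$.

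For the second, consider the first time of equality, say with $\Delta_k>\Delta_{k'}$, where $k'=k+d$. Then $k'>s/M'$ and $v:=\cN\rho L(d/k)^{\beta/2}\le2\cN\rho$. So $d/k\to0$ as $L\to\infty$. In this range of $k$ we have $R(k,k)\asymp r(k)\ge c\kappa k$. We evaluate $\partial_\tau(\Delta_k-\Delta_{k'})$ by \eqref{eq:diff}. The terms with $\kappa$, the error terms and the jumps with $b>k/2$ contribute $O(\cN\rho\,r(k))$.

For $d<b\le k/2$, we have $(\Delta_{k-b}-\Delta_{k'-b})-(\Delta_k-\Delta_{k'})\le Cvb/k$. Such a jump therefore contributes at most $C\cN\rho\,\big(c_b(k)b/k+|c_b(k)-c_b(k')|\big)$. By \eqref{eq:ties} and \eqref{eq:star}, these terms also sum to $O(\cN\rho\,r(k))$.

For $b\le d$, put $z=b/d$. Comparison with the pairs $(k-b,k')$ and $(k,k'-b)$ gives
\[
\Delta_{k-b}-\Delta_k\le v\big((1+z)^{\beta/2}-1+Cb/k\big),\qquad\Delta_{k'}-\Delta_{k'-b}\le v\big((1-z)^{\beta/2}-1\big).
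\]
By \eqref{eq:ties}, $c_b(k')=(1+o(1))c_b(k)$ as $L\to\infty$. So these jumps contribute at most
\[
-cv\sum_{b\le d}c_b(k)z^2+o(vR(k,d))+CvR(k,k).
\]
For large $L$ we have $d\le k_*/M_1$. By \eqref{eq:gain} and \eqref{eq:R}, the last expression is at most $-cv\nu(k,d)\le-cL\cN\rho\,r(k)$. The total is negative for large $L$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Let $\eta=1/20$. By Lemma \ref{lem:decay}, choose $A$ so that $|\Delta_k-\delta\rho|\le\eta\cN\rho$ for $k\ge Ak_*/2$. Take $M'$ and $L$ from Lemma \ref{lem:equi}, and choose $0<z\le1/2$ with $L(2z)^{\beta/2}\le\eta$. The functions $e^{-jy}$, $j\ge1$, span a dense subspace of $L^1(0,\infty)$. Fix a finite combination $\sum_ja_je^{-jy}$ within distance $\eta$ of the uniform density on $[1,1+z]$.

Let $s/M'\le k\le Ak_*/2$. The average of $\Delta$ over $[k,(1+z)k]$ is within $4\eta\cN\rho$ of $\Delta_k$. It is also within $\eta\cN\rho$ of $\sum_j(a_j/j)\,\delta\Phi(j/k)$. For small $\tau_0$, Lemma \ref{lem:laplace} bounds this sum, and $|\delta\rho|=|\delta\Phi(0)|$, by $\eta\cN\rho$. Hence $|\Delta_k|\le6\eta\cN\rho$ for all $k$ and all $\tau\le\tau_0$. Since $\cN$ is finite, this forces $\cN=0$.

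The two solutions thus coincide as functions of $\tau\le\tau_0$. As $t=t_c+\int_0^\tau d\tau'/g_\infty$, they coincide as functions of $t$ on an interval beyond $t_c$. By Lemma \ref{lem:late} they coincide at all times. The solution is unique, and the theorem follows as explained in Section \ref{sec:eq}.
\end{proof}

Theorems \ref{thm:crit} and \ref{thm:reg} together prove Theorem \ref{thm:main}.

\section{Concluding remarks and open problems}\label{sec:end}

\noindent\textbf{1.} The main open problem is to verify \eqref{R} for $K=2$. The difficulty is to show that the large components do not split into two packs, on distant scales, that approach blow-up at almost the same time. For large $K$, Lemma \ref{lem:pack} excludes this with much room to spare. For $K=2$ one would need a similar invariant region with sharp constants, perhaps found with the help of a computer. We have not tried to compute $K_0$.

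\medskip\noindent\textbf{2.} Under \eqref{R}, Lemma \ref{lem:rough} determines the order of the giant component from the critical distribution: $\rho(t_c+\eps)\asymp P(s)$, where $sP(s)^K\asymp1/\eps$. Hence, if $P(k)=k^{-a+o(1)}$, then $\rho(t_c+\eps)=\eps^{a/(1-Ka)+o(1)}$. We do not know whether the exponent $a$ exists, even for large $K$.

\medskip\noindent\textbf{3.} Our proof passes through subsequential limits, and so gives no rate of convergence in $n$. It would be interesting to obtain one, and to decide whether the sum rule, which minimizes the sum of the two sizes, converges as well.

\begin{thebibliography}{99}
\bibitem{ADS} D. Achlioptas, R. M. D'Souza and J. Spencer, Explosive percolation in random networks, \emph{Science} 323 (2009), 1453--1455.
\bibitem{A} M. Anastos, Constructing Hamilton cycles and perfect matchings efficiently, arXiv:2209.09860.
\bibitem{ABKU} Y. Azar, A. Broder, A. Karlin and E. Upfal, Balanced allocations, \emph{SIAM J. Comput.} 29 (1999), 180--200.
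\bibitem{BF} T. Bohman and A. Frieze, Avoiding a giant component, \emph{Random Structures Algorithms} 19 (2001), 75--85.
\bibitem{dC} R. A. da Costa, S. N. Dorogovtsev, A. V. Goltsev and J. F. F. Mendes, Explosive percolation transition is actually continuous, \emph{Phys. Rev. Lett.} 105 (2010), 255701.
\bibitem{ER} P. Erd\H{o}s and A. R\'enyi, On the evolution of random graphs, \emph{Publ. Math. Inst. Hungar. Acad. Sci.} 5 (1960), 17--61.
\bibitem{IL} H. Ishii and P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, \emph{J. Differential Equations} 83 (1990), 26--78.
\bibitem{KLS} M. Krivelevich, E. Lubetzky and B. Sudakov, Hamiltonicity thresholds in Achlioptas processes, \emph{Random Structures Algorithms} 37 (2010), 1--24.
\bibitem{LKP} H. K. Lee, B. J. Kim and H. Park, Continuity of the explosive percolation transition, \emph{Phys. Rev. E} 84 (2011), 020101(R).
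\bibitem{NZ} R. Normand and L. Zambotti, Uniqueness of post-gelation solutions of a class of coagulation equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 28 (2011), 189--215.
\bibitem{Rath} B. R\'ath, Mean field frozen percolation, \emph{J. Stat. Phys.} 137 (2009), 459--499.
\bibitem{RW1} O. Riordan and L. Warnke, Achlioptas process phase transitions are continuous, \emph{Ann. Appl. Probab.} 22 (2012), 1450--1464.
\bibitem{RW2} O. Riordan and L. Warnke, The evolution of subcritical Achlioptas processes, \emph{Random Structures Algorithms} 47 (2015), 174--203.
\bibitem{RW3} O. Riordan and L. Warnke, Convergence of Achlioptas processes via differential equations with unique solutions, \emph{Combin. Probab. Comput.} 25 (2016), 154--171.
\bibitem{RW4} O. Riordan and L. Warnke, Achlioptas processes are not always self-averaging, \emph{Phys. Rev. E} 86 (2012), 011129.
\bibitem{SW} J. Spencer and N. Wormald, Birth control for giants, \emph{Combinatorica} 27 (2007), 587--628.
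\end{thebibliography}
\end{document}
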